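\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbf A}
\newcommand{\Ga}{\mathbf G_{\mathrm a}}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\sE}{\mathscr E}
\newcommand{\sO}{\mathscr O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\title{Affine coordinates on group schemes and their homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dolgachev--Weisfeiler conjecture on affine fibrations arose in 1974 from the study of unipotent group schemes. It is false in general, even over a discrete valuation ring, but Waterhouse proved it over such rings for commutative group schemes. We prove it over any Dedekind domain or valuation ring for all unipotent group schemes, and also for homogeneous spaces under group schemes with split unipotent fibers. Over a base of higher dimension we prove it after a proper birational modification. We also show that every smooth affine group scheme with connected fibers over a discrete valuation ring is covered by open subschemes of affine space after an extension of the base.
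\end{abstract}

\maketitle

\section{Introduction}

\subsection{Unipotent groups}

Unipotent groups are hopeless to classify, but their underlying varieties are as simple as possible. By a theorem of Lazard, an affine algebraic group over a field is split unipotent if and only if it is isomorphic as a scheme to an affine space. Weisfeiler and Dolgachev \cite{WD} studied what remains of this in families. They were led to conjecture \cite[3.8.3ff.]{WD} that, over a normal locally noetherian base, a flat affine scheme of finite type whose fibers are affine $n$-spaces is Zariski-locally isomorphic to $\bA^n$.

The conjecture holds for $n=1$ \cite{KM}, and for $n=2$ over a discrete valuation ring (DVR) containing $\mathbf Q$ \cite{Sathaye}. Asanuma \cite{Asanuma} gave counterexamples with $n=2$ over DVRs of positive residue characteristic, and the recent preprint \cite{OAI} gives one with $n=3$ over the complex affine line. Our first theorem shows that nothing of this kind happens in the setting from which the conjecture came.

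If $G$ is a group scheme over $S$, then a \textit{homogeneous $G$-scheme} is a smooth separated finitely presented $S$-scheme $X$ with an action of $G$, such that every geometric fiber of $X$ is a single orbit. We do not assume that the stabilizers are smooth or connected, that $X$ is affine, or that $X$ has a section.

\begin{theorem}\label{thm:valuation}
Let $R$ be a valuation ring, and let $G$ be a smooth affine $R$-group scheme with split unipotent fibers. Every homogeneous $G$-scheme $X$ is isomorphic to $\bA^n_R$ for some $n$. In particular, this holds for $X=G$.
\end{theorem}

By Lazard's theorem, the hypothesis on $G$ says exactly that its fibers are affine spaces. The following cases were known.
\begin{enumerate}
\item If $R$ is a field, the theorem is due to Rosenlicht \cite{Rosenlicht}.
\item If $X=G$ and $R$ contains $\mathbf Q$, one can use the exponential map.
\item For $X=G$, results under additional hypotheses were obtained in \cite{WD}; see \cite{Tong} for a modern account and \cite{WW} for relative dimension one.
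\item If $R$ is a DVR and $X=G$ is \textit{commutative}, the theorem is due to Waterhouse \cite{Waterhouse}.
\end{enumerate}
As far as we know, the general case of a noncommutative group over a DVR was open. The theorem has the following global form.

\begin{theorem}\label{thm:global}
Let $S$ be a separated noetherian integral scheme, let $G$ be a smooth $S$-affine group scheme with connected unipotent fibers, and let $X$ be a homogeneous $G$-scheme.
\begin{enumerate}
\item If $S$ is the spectrum of a Dedekind domain and the fibers of $G$ are split, then $X$ is isomorphic to a vector bundle over $S$.
\item There is a proper, generically finite surjection $S'\to S$, with $S'$ integral, such that $X_{S'}$ is an affine space Zariski-locally on $S'$. It can be taken birational if the fibers of $G$ are split, and it is finite flat if $S$ is a Dedekind scheme.
\end{enumerate}
\end{theorem}

For example, let $G$ be a smooth affine $\mathbf Z$-group scheme with connected unipotent fibers, and let $H\subset G$ be a flat closed subgroup scheme. The quotient $G/H$ is a scheme by \cite[4.C]{Anantharaman}, and we obtain $G/H\cong\bA^n_{\mathbf Z}$. When $\dim S\geq2$, we do \textit{not} claim that the modification in (2) can be omitted.

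\subsection{Linear algebraic groups}

A connected linear algebraic group over an algebraically closed field need not be an affine space, but it is covered by translates of its big cell, which is isomorphic to $\Gm^r\times\bA^d$. This also persists over a DVR.

\begin{theorem}\label{thm:linear}
Let $R$ be a DVR, and let $G$ be a smooth affine $R$-group scheme with connected fibers. After passing to a suitable extension of DVRs, there is an open subscheme $W\subset G$ whose special fiber is a big cell, and an open embedding $W\to(\Gm^r\times\bA^d)_R$ which is an isomorphism on special fibers. Moreover, $G$ is covered by $G(R)$-translates of $W$.
\end{theorem}

Some extension is necessary, since there are non-rational tori. Such charts are classical for reductive group schemes \cite[XXII, 4.1.2]{SGA3}, and big cells are part of the construction of the Bruhat--Tits group schemes \cite{BT}. In both cases they are built from smooth models of a maximal torus and of the root groups. Theorem~\ref{thm:linear} assumes nothing about such subgroups, and the two fibers may have different ranks.

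\subsection{Outline of the proofs}

Over a field, one obtains coordinates from a composition series with quotients $\Ga$. Over a DVR such a series need not exist, even after extension (Example~\ref{ex:no-series}). We use instead the strategy of \cite{Waterhouse}, which is based on the N\'eron blow-ups of \cite{WW}.
\begin{enumerate}
\item Map the given scheme to a simpler model of its generic fiber.
\item Make the image of the special fiber into a coordinate subspace, by a change of variables simple enough to lift to $R$.
\item Blow up this subspace and repeat.
\end{enumerate}
Waterhouse carries out (2) by comparing coordinate systems on a commutative group. Our replacement is Proposition~\ref{prop:JH}, which says that any two triangular coordinate systems on a homogeneous space of a split unipotent group differ by a tame automorphism. If $R$ is not discrete, then there is no uniformizer to use in (3). We divide by the error in a best approximation (Lemma~\ref{lem:approx}), and the process terminates because a stabilizer in the special fiber shrinks.

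Homogeneous spaces are also the key to Theorem~\ref{thm:linear}, because a big cell is the product of a torus and a homogeneous space of a unipotent group. For that theorem, step (1) uses the Hom-properness of reductive groups proved by Cotner \cite{Cotner}, together with McNinch's linear filtrations \cite{McNinch}.

\subsection{Notation and conventions}

For a valuation ring $R$, we write $K$, $\fm$, and $k$ for its fraction field, maximal ideal, and residue field. If $R$ is a DVR, then $\pi$ denotes a uniformizer. The coordinate ring of an affine $R$-scheme $X$ is $R[X]$. A single letter often stands for a tuple of functions.

By Lazard's theorem \cite[IV, \S4, 4.1]{DG}, an affine algebraic group over a field is isomorphic to an affine space if and only if it has a central series with quotients $\Ga$. These are the \textit{split unipotent} groups. Over a perfect field, every smooth connected unipotent group is split.

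\section{Generalities}

This section records the elementary facts about coordinates and blow-ups which are used below.

\subsection{Tame equivalence}

Let $\Lambda$ be a ring. A \textit{coordinate system} on a $\Lambda$-scheme $Y$ is a tuple $x=(x_1,\dots,x_n)$ of functions defining an isomorphism $Y\to\bA^n_\Lambda$. An automorphism of $\bA_\Lambda^n$ is \textit{tame} if it is a composite of permutations of the variables and substitutions
\[
x_i\longmapsto ax_i+f,\qquad a\in\Lambda^\times,\quad f\in\Lambda[x_j: j\neq i].
\]
Two coordinate systems are \textit{equivalent} if they differ by a tame automorphism.

\begin{lemma}\label{lem:tame}
Let $k$ be a field.
\begin{enumerate}
\item Every tame automorphism over $k$ lifts to a tame automorphism over any local ring with residue field $k$.
\item Every automorphism of the $k$-group $\Ga^2$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
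For (1), lift each generator. An automorphism as in (2) has the form
\[
(x,y)\longmapsto(f_1(x)+g_1(y),\ f_2(x)+g_2(y))
\]
with additive polynomials $f_i,g_i$. If $f_2\neq0$ and $\deg f_1\geq\deg f_2$, then subtracting an additive monomial in the second component from the first lowers $\deg f_1$. By the Euclidean algorithm we reduce to the case $f_2=0$. The kernel of $f_1$ is then trivial as a scheme, so $f_1$ has degree one. A further tame substitution removes $g_1$, and $g_2$ has degree one for the same reason.
\end{proof}

\subsection{Birational morphisms}

\begin{lemma}\label{lem:birational}
Let $R$ be a domain, and let $f\colon X\to E$ be a morphism of flat finitely presented $R$-schemes, with $X$ separated. If $f$ is faithfully flat on every fiber and is an isomorphism on the generic fiber, then $f$ is an isomorphism.
\end{lemma}

\begin{proof}
By \cite[IV, 11.3.10]{EGA}, $f$ is faithfully flat, so $X\times_EX$ is $R$-flat. The diagonal is a closed subscheme containing its generic fiber, hence is all of $X\times_EX$. Thus $f$ is both an fppf cover and a monomorphism.
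\end{proof}

Let $R$ be a DVR, let $\sE$ be a smooth affine $R$-group scheme, and let $H\subset\sE_k$ be a smooth closed subgroup with ideal $I\subset R[\sE]$. The \textit{dilatation} (or N\'eron blow-up) of $\sE$ along $H$ is
\[
\sE'=\Spec R[\sE][I/\pi].
\]
By \cite[\S3.2]{BLR}, it is a smooth affine $R$-group scheme with the same generic fiber as $\sE$, and its formation as a scheme is local on $\sE$. A homomorphism $G\to\sE$ from a flat $R$-group scheme factors through $\sE'$ as soon as $G_k$ maps into $H$.

\section{Results over a field}

In this section $k$ is a field. We first compare coordinate systems on a homogeneous space, and then use the comparison to straighten orbits. Section~\ref{ss:cells} is needed only for Theorem~\ref{thm:linear}.

\subsection{Triangular coordinates}

Let $U$ be a split unipotent $k$-group. Every homogeneous $U$-scheme has a $k$-point \cite[15.11]{Borel}, so it is of the form $U/H$ for a closed subgroup scheme $H$. By generic flatness and translation, equivariant morphisms between homogeneous $U$-schemes are faithfully flat.

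\begin{definition}
A coordinate system $x$ on a scheme $Y$ with a $U$-action is \textit{triangular} if, for each $i$, the function $x_i(uy)-x_i(y)$ on $U\times Y$ lies in $k[U][x_1,\dots,x_{i-1}]$.
\end{definition}

We need Rosenlicht's theorem in the following form.

\begin{lemma}\label{lem:existence}
Let $Y=U/H$, and let $1=U_0\subset\dots\subset U_N=U$ be a central series with quotients $\Ga$. Each $Y_i=U/U_iH$ is affine, and $Y$ has a triangular coordinate system such that each $k[Y_i]$ is generated by an initial segment of it.
\end{lemma}

\begin{proof}
By centrality, $U_{i-1}H$ is normal in $U_iH$. Thus $Y_{i-1}\to Y_i$ is a torsor under $U_iH/U_{i-1}H$, for an action commuting with $U$. This group is a quotient of $\Ga$, so it is trivial or isomorphic to $\Ga$ \cite[IV, \S2, 1.1]{DG}. Argue by descending induction on $i$. In the nontrivial case, the torsor is trivial because $Y_i$ is affine. If $x\colon Y_{i-1}\to\Ga$ is a trivialization, then $x(uy)-x(y)$ is $\Ga$-invariant, so it is a function on $U\times Y_i$. We append $x$ to the coordinates on $Y_i$.
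\end{proof}

\begin{prop}\label{prop:JH}
Any two triangular coordinate systems on a homogeneous $U$-scheme $Y$ are equivalent.
\end{prop}

\begin{proof}
We use induction on $n=\dim Y$, the case $n=0$ being trivial. Write $Y=U/H$. The group scheme of $U$-equivariant automorphisms of $Y$ is $A=N_U(H)/H$. For a closed subgroup scheme $V\subset A$ with preimage $\widetilde V\subset N_U(H)$, the quotient $Y/V=U/\widetilde V$ is homogeneous and $Y\to Y/V$ is a $V$-torsor.

If $x$ is triangular, then translations in $x_n$ commute with $U$. They form a closed subgroup $D_x\cong\Ga$ of $A$, and $(x_1,\dots,x_{n-1})$ is a triangular coordinate system on $Y/D_x$. Let $x'$ be a second triangular system.

Suppose first that $D_x=D_{x'}$. By induction, the first $n-1$ coordinates of $x$ and $x'$ are equivalent. The two identifications of $D_x$ with $\Ga$ differ by a scalar, so $x_n'-ax_n\in k[x_1,\dots,x_{n-1}]$ for some $a\in k^\times$. Hence $x$ and $x'$ are equivalent.

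Suppose next that $D_x$ and $D_{x'}$ are distinct and commute. Then $V=D_xD_{x'}$ is a smooth commutative unipotent group of dimension two. The subgroup $D_x$ is a direct factor of $V$. In characteristic $0$ this is linear algebra, and in characteristic $p$ it follows from \cite[B.1.12]{CGP}, since $V$ is killed by $p$. The complement $V/D_x$ is a nontrivial quotient of $D_{x'}$, so it is isomorphic to $\Ga$. By symmetry, there are isomorphisms $\alpha,\alpha'\colon V\to\Ga^2$ carrying $D_x$ and $D_{x'}$, respectively, to $0\times\Ga$.

Choose a triangular coordinate system $w$ on $Y/V$ and a trivialization $\theta\colon Y\to V$ of the torsor $Y\to Y/V$. Both $(w,\alpha\theta)$ and $(w,\alpha'\theta)$ are triangular coordinate systems on $Y$. By the first case they are equivalent to $x$ and $x'$, respectively, and by Lemma~\ref{lem:tame}(2) they are equivalent to each other.

In general, let $x''$ be the system constructed in Lemma~\ref{lem:existence}. Then $D_{x''}=U_iH/H$, where $i$ is least with $U_i\not\subset H$. Since $[U_i,U]\subset U_{i-1}\subset H$, this subgroup is central in $A$. The two preceding cases show that $x$ and $x'$ are both equivalent to $x''$.
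\end{proof}

We call a coordinate system on a homogeneous $U$-scheme \textit{distinguished} if it is equivalent to a triangular one. A system which is triangular for $U$ is triangular for every subgroup. Therefore replacing $U$ by a transitive split subgroup does not change the distinguished systems.

\subsection{Orbits}

\begin{prop}\label{prop:straighten}
Let $U$ act on $\bA^n_k$ so that the coordinate system $v=(v_1,\dots,v_n)$ is triangular. Let $Y$ be a homogeneous $U$-scheme, and let $f\colon Y\to\bA_k^n$ be equivariant. Then $v$ is equivalent to a coordinate system $(x_1,\dots,x_m,y_1,\dots,y_r)$ such that
\begin{enumerate}
\item $f^*y_j=0$ for all $j$;
\item the function $y_j(uz)-y_j(z)$ on $U\times\bA^n_k$ lies in the ideal $(y_1,\dots,y_{j-1})$;
\item the $U$-stable subscheme $O=\{y=0\}$ is homogeneous, and $x$ is triangular on $O$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $n$. If $\bA^n_k$ is homogeneous, take $r=0$. Otherwise, let $l\geq1$ be least such that $P=\Spec k[v_1,\dots,v_l]$ is not homogeneous. Letting $\Ga$ translate $v_l$, we make $P$ a homogeneous $(U\times\Ga)$-scheme on which $(v_1,\dots,v_l)$ is triangular.

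Apply Lemma~\ref{lem:existence} to a central series of $U\times\Ga$ whose penultimate term is $U$. The corresponding quotient of $P$ is not a point, since $U$ is not transitive. We obtain a triangular system $(y_1,v_2',\dots,v_l')$ on $P$ in which $y_1$ is $U$-invariant. By Proposition~\ref{prop:JH}, it is equivalent to $(v_1,\dots,v_l)$. The invariant function $f^*y_1$ is an element of $k$, and after subtracting it we have $f^*y_1=0$.

Now $f$ factors through the $U$-stable hyperplane $\{y_1=0\}$, on which $(v_2',\dots,v_l',v_{l+1},\dots,v_n)$ is triangular. Apply the induction hypothesis there, and extend the resulting tame automorphism to $\bA^n_k$ by fixing $y_1$.
\end{proof}

\subsection{Big cells}\label{ss:cells}

Assume that $k$ is algebraically closed, and let $E$ be a smooth connected affine $k$-group. Choose a maximal torus $T$ and Borel subgroups $B,B^-\supset T$ whose images in the reductive quotient of $E$ are opposite. Let $U$ and $U^-$ be their unipotent radicals. The subvariety $Y=U^-U$ is homogeneous under $U^-\times U$, acting by $(g,h)\cdot\omega=g\omega h^{-1}$. Multiplication $Y\times T\to E$ is an open embedding, being the base change of the corresponding map for the reductive quotient. Its image $\Omega$ is a \textit{big cell}.

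A \textit{standard chart} of $E$ is an isomorphism $\Omega\to\Gm^r\times\bA^d$ given by a basis of the character group of $T$ and a distinguished coordinate system on $Y$. The pairs $(T,B)$ are all conjugate. Hence any two standard charts differ by an inner automorphism of $E$, an element of $\mathrm{GL}_r(\mathbf Z)$, and a tame automorphism of $\bA^d$. We use a subscript $H$ for the corresponding objects attached to another group $H$.

\begin{lemma}\label{lem:subgroup}
Let $H\subset E$ be a smooth connected closed subgroup. There are a standard chart $(t,s,x,y)$ on a big cell $\Omega$ of $E$, with $(t,s)$ the toral coordinates, a big cell $\Omega_H$ of $H$, and a smooth connected subgroup $V\subset U_H^-\times U_H$ transitive on $Y_H$, with the following properties.
\begin{enumerate}
\item $H\cap\Omega=\Omega_H$, and this subscheme is defined by the tuple $w=(s-1,y)$. The restriction of $(t,x)$ is a standard chart of $H$, and $x$ is triangular for $V$ on $Y_H$.
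\item If $(g,h)$ is a $k$-point of $V$ or of $1\times T_H$, then $\omega\mapsto g\omega h^{-1}$ preserves $\Omega$ and pulls $w$ back to $Lw$, for a matrix $L$ over $k[\Omega]$. In the first case $L|_{Y_H}$ is lower unitriangular, and in the second case $L=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal torus $T_H$ of $H$ and a cocharacter $\lambda$ of $T_H$ which pairs nontrivially with all nonzero weights on $\Lie H$. We use the subgroups attached to $\lambda$ in \cite[2.1.8]{CGP}. The centralizer $Z_H(\lambda)$ is a Cartan subgroup, so it equals $T_H\times C$ with $C$ smooth, connected and unipotent. Put
\[
V^-=U_H(-\lambda),\qquad V^+=C\cdot U_H(\lambda),\qquad V=V^-\times V^+.
\]
Multiplication $V^-\times V^+\times T_H\to H$ is an open embedding. Let $B_H$ and $B_H^-$ be the preimages of the Borel subgroups defined by $\lambda$ and $-\lambda$ in the reductive quotient of $H$. Then $V\subset U_H^-\times U_H$. The orbit $V^-V^+$ has the same dimension as $Y_H$, and it is closed because $V$ is unipotent \cite[4.10]{Borel}. Thus it equals $Y_H$.

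Choose a Borel subgroup $B_1$ of $Z_E(\lambda)$ containing $T_H\times C$, and a maximal torus $T\supset T_H$ of $B_1$. The image of $B_1U_E(\lambda)$ in the reductive quotient of $E$ is a Borel subgroup, whose opposite contains the image of $U_E(-\lambda)$. Let $B$ and $B^-$ be their preimages. Then $V\subset U^-\times U$, so $Y_H\subset Y$.

Apply Proposition~\ref{prop:straighten} to the group $V$ and the inclusion $Y_H\to Y$. This gives a distinguished system $(x,y)$ on $Y$ with $Y_H=\{y=0\}$. Choose a basis $(t,s)$ of characters of $T$ with $T_H=\{s=1\}$. Then $\Omega_H=\{w=0\}$ is closed in $\Omega$ and dense open in $H$, so it equals $H\cap\Omega$. This proves (1).

The maps in (2) preserve both $\Omega$ and $H$, so a matrix $L$ exists. Right translation by $T_H$ fixes $s$ and $y$, so in the second case we may take $L=1$. An element of $V$ fixes $s$, and on $Y$ it fixes $y_j$ modulo $(y_1,\dots,y_{j-1})$. Comparing linear terms in $w$ along $Y_H$ shows that $L|_{Y_H}$ is lower unitriangular.
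\end{proof}

\begin{lemma}\label{lem:extension}
Let $q\colon E'\to H$ be a smooth surjective homomorphism of smooth connected affine $k$-groups, with connected unipotent kernel. Let $(t,x)$ be a standard chart on $\Omega_H$, with $x$ triangular for a smooth connected subgroup $V\subset U_H^-\times U_H$ which is transitive on $Y_H$. Let $z$ be a tuple of functions identifying $\Omega'=q^{-1}(\Omega_H)$ with $\Omega_H\times\bA^c$.

Suppose that for each $(g,h)\in E'(k)^2$ lying over $V$ or over $1\times T_H$ we have
\begin{equation}\label{eq:affine}
z(g\omega h^{-1})=L(q(\omega))\,z(\omega)+b(q(\omega)),
\end{equation}
where $L$ and $b$ have entries in $k[\Omega_H]$, with $L|_{Y_H}$ lower unitriangular in the first case and $L=1$ in the second. Then $(t,x,z-f)$ is a standard chart of $E'$ for some $f\in k[\Omega_H]^c$.
\end{lemma}

\begin{proof}
A maximal torus $T'$ of $q^{-1}(T_H)$ maps isomorphically to $T_H$. Together with the preimages of $B_H$ and $B_H^-$, it exhibits $\Omega'$ as a big cell $Y'T'$, where $Y'=q^{-1}(Y_H)$. The preimage of $V$ in $E'\times E'$ is smooth, connected, unipotent, and transitive on $Y'$. By \eqref{eq:affine}, the system $(x,z)$ on $Y'$ is triangular for this group, so it is distinguished.

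For $\omega\in Y'$ and $\tau\in T'$, set $f(\omega\tau)=z(\omega\tau)-z(\omega)$. By the second case of \eqref{eq:affine}, this depends only on $q(\omega\tau)$. The functions $x$ and $z-f$ are right $T'$-invariant and restrict to $(x,z)$ on $Y'$, as required.
\end{proof}

\section{Homogeneous spaces over a base}

We now prove Theorems~\ref{thm:valuation} and~\ref{thm:global}. We begin with an example showing that the proof of Lemma~\ref{lem:existence} cannot be carried out over a DVR.

\begin{example}\label{ex:no-series}
Let $R$ be a DVR of mixed characteristic $(0,p)$. Let $H\subset(\Ga^2)_k$ be the image of the closed embedding $t\mapsto(t^{p^2},t+t^p)$, and let $G$ be the dilatation of $\Ga^2$ along $H$. Its special fiber is isomorphic as a scheme to $H\times\bA^1$.

A homomorphism $G\to\Ga$ is a linear form $ax+by$ on the generic fiber. If it is nonzero on $G_k$, then $a,b\in R$ generate the unit ideal, and its reduction is $\bar a t^{p^2}+\bar b(t+t^p)$. This has degree greater than one in $t$, so its kernel is not both smooth and connected. Thus $G$ has no composition series with quotients $\Ga$, and the same argument applies after any extension of DVRs.
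\end{example}

\subsection{Valuation rings of rank one}

In this subsection $R$ is a valuation ring of rank one, and $G$ and $X$ are as in Theorem~\ref{thm:valuation}. Both fibers of $X$ are affine spaces by Lemma~\ref{lem:existence}. Put $n=\dim X_K$ and $A=\Gamma(X,\sO_X)$, and fix $\xi\in X(k)$. By flatness, $A\subset A\otimes_RK=K[X_K]$, and an element of $A$ vanishes on $X_{R/a}$ if and only if it lies in $aA$. The action gives a homomorphism $\rho\colon A\to R[G]\otimes_RA$.

\begin{lemma}\label{lem:approx}
Let $(x_1,\dots,x_m,y_1,\dots,y_r)$ be elements of $A$ forming a coordinate system on $X_K$, with $r>0$. Suppose that on $X_k$ the $x_i$ are algebraically independent and the $y_j$ vanish. Then there are a nonzero $a\in\fm$, polynomials $b_j\in\fm R[x]$, and elements $z_j\in A$ such that
\begin{enumerate}
\item $y_j=b_j+az_j$ for all $j$;
\item the restriction of some $z_j$ to $X_k$ does not lie in $k[x]$;
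\item the monomials in $x$ form part of an $R/a$-basis of $\Gamma(X_{R/a},\sO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First we find a nonzero $c\in\fm$ with $y_1\notin R[x]+cA$. If $y_1\in R[x]+cA$, then the form
\[
\eta=dx_1\wedge\dots\wedge dx_m\wedge dy_1\wedge\dots\wedge dy_r\in\Gamma(X,\Omega^n_{X/R})
\]
is divisible by $c$. The henselization $R^h$ is a valuation ring with the same value group as $R$, and $\xi$ lifts to $X(R^h)$ by smoothness. The value of $\eta$ at this lift is an element of a free $R^h$-module of rank one. It is nonzero, because $\eta$ vanishes nowhere on $X_K$. Hence any $c$ of sufficiently large valuation will do.

Next we claim that $\Gamma(X_{R/c},\sO)$ has an $R/c$-basis containing the monomials in $x$. Since $R$ has rank one, every element of $\fm/cR$ is nilpotent. Thus $R/c$ is a filtered union of artin local subrings, namely localizations of its finitely generated subrings. The scheme $X_{R/c}$ and the functions $x$ descend to a smooth finitely presented scheme $X_\Lambda$ over one such subring $\Lambda$. The special fiber of $X_\Lambda$ becomes $X_k$ after a field extension. It is therefore affine, and the monomials in $x$ are linearly independent on it. It follows that $X_\Lambda$ is affine. For a flat module over an artin local ring, any lift of a basis of the reduction is a basis. The claim follows by base change.

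Expand each $y_j$ in such a basis. All coefficients lie in $\fm/cR$, because $y_j$ vanishes on $X_k$. Let $b_j\in\fm R[x]$ lift the part involving the monomials in $x$. The finitely many remaining coefficients, for all $j$ together, are not all zero, by the choice of $c$. Let $a\in\fm$ lift one of them which divides all the others. Then $c\in a\fm$, which gives (3). Each $y_j-b_j$ vanishes on $X_{R/a}$, which gives (1).

Finally, suppose that $a$ lifts the coefficient of the basis element $e$ in $y_j$. If $\gamma\in R$ lifts the coefficient of $e$ in $z_j$, then $a\gamma\equiv a\pmod c$, so $\gamma\equiv1\pmod\fm$. Since $e$ is not a monomial in $x$, this proves (2).
\end{proof}

\begin{prop}\label{prop:rank-one}
There is a coordinate system on $X$ which is distinguished on both fibers.
\end{prop}

\begin{proof}
Call $v\in A^n$ \textit{admissible} if it satisfies the following conditions.
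\begin{enumerate}
\item[(a)] It is a distinguished coordinate system on $X_K$.
\item[(b)] We have $\rho(R[v])\subset R[G]\otimes_RR[v]$. Thus $G$ acts on $E_v=\Spec R[v]\cong\bA^n_R$, and $X\to E_v$ is equivariant.
\item[(c)] It is triangular on $(E_v)_k$.
\end{enumerate}
Admissible tuples exist. Indeed, start with a triangular system on $X_K$. For $i=1,\dots,n$ in turn, multiply $v_i$ by a nonzero element of $R$ so that $v_i\in A$ and $\rho(v_i)-v_i\in R[G][v_1,\dots,v_{i-1}]$.

For admissible $v$, let $B_v\subset k[X_k]$ be the subalgebra generated by $v$, and let $H_v\subset G_k$ be the scheme-theoretic stabilizer of the image of $\xi$ in $(E_v)_k$. By Proposition~\ref{prop:straighten}, $\Spec B_v$ is the orbit $G_k/H_v$. Hence $B_v\subsetneq B_{v'}$ implies $H_{v'}\subsetneq H_v$. Since $G_k$ is noetherian, we can choose an admissible $v$ with $B_v$ maximal.

Apply Proposition~\ref{prop:straighten} to $X_k\to(E_v)_k$, and lift the resulting tame automorphism to $R$. This gives $R[v]=R[x_1,\dots,x_m,y_1,\dots,y_r]$, where the reduction of $(x,y)$ has the properties listed there. In particular, $B_v$ is the polynomial ring $k[x]$. We claim that $r=0$.

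If not, apply Lemma~\ref{lem:approx}. Replacing $y_j$ by $y_j-b_j$ does not change its reduction on $(E_v)_k$, so we can assume $y=az$. We show that $(x,z)$ is admissible. Condition (a) is clear. Write
\[
\rho(y_j)=e_j+\sum_i c_{ji}(x,y)\,y_i,\qquad e_j\in R[G][x],\quad c_{ji}\in R[G][x,y].
\]
Both $\rho(y_j)$ and the $y_i$ vanish on $(G\times X)_{R/a}$, so $e_j$ does too. By Lemma~\ref{lem:approx}(3), we have $e_j=ae_j'$ with $e_j'\in R[G][x]$. Consequently
\[
\rho(z_j)=e_j'+\sum_i c_{ji}(x,az)\,z_i,\qquad \rho(x_i)\in R[G][x,az],
\]
which proves (b). Now reduce these formulas modulo $\fm$. The action on $x$ becomes the action on the subspace $\{y=0\}$ of $(E_v)_k$, which is triangular. The matrix $(c_{ji}(x,0))$ becomes lower unitriangular, by Proposition~\ref{prop:straighten}(2). This proves (c). But $B_{(x,z)}\supsetneq B_v$ by Lemma~\ref{lem:approx}(2), a contradiction.

Thus $r=0$, and $X_k\to(E_v)_k$ is an equivariant morphism of homogeneous schemes. By Lemma~\ref{lem:birational}, the morphism $X\to E_v$ is an isomorphism.
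\end{proof}

\subsection{General valuation rings}

\begin{proof}[Proof of Theorem~\ref{thm:valuation}]
Suppose first that $R$ has finite rank. We show by induction on the rank that $X$ has a coordinate system which is distinguished on every fiber. Ranks zero and one are covered by Lemma~\ref{lem:existence} and Proposition~\ref{prop:rank-one}.

Otherwise, choose a prime $\fp\neq0,\fm$. By induction there are such systems over $R_\fp$ and over $R/\fp$. Their restrictions to $X_{k(\fp)}$ are equivalent by Proposition~\ref{prop:JH}. Using Lemma~\ref{lem:tame}(1), we change the first system so that the restrictions agree. Since $\fp R_\fp=\fp$, the sequence
\[
0\to R\to R_\fp\times R/\fp\to k(\fp)\to0
\]
is exact, and it remains so after tensoring with $\sO_X$. The two systems therefore glue to a morphism $X\to\bA^n_R$. This is an isomorphism on every fiber, hence an isomorphism \cite[IV, 17.9.5]{EGA}.

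Now let $R$ be arbitrary. For each prime $\fp$, an isomorphism of $G_{k(\fp)}$ with an affine space spreads out over $(R/a)[1/b]$ for some $a\in\fp$ and $b\notin\fp$. By compactness of the constructible topology, finitely many of these subschemes cover $\Spec R$. The ring $R$ is the filtered union of the valuation rings $R_0=R\cap K_0$, where $K_0$ runs over the finitely generated subfields of $K$, and each $R_0$ has finite rank. The group $G$, the smooth separated scheme $X$, the action, and the finitely many isomorphisms just chosen all descend to some $R_0$. As $\Spec R\to\Spec R_0$ is surjective, the descended group has split unipotent fibers and the descended scheme is homogeneous. The first case now applies.
\end{proof}

\subsection{Global results}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
In (1), Theorem~\ref{thm:valuation} applies to every local ring of $S$. By spreading out, $X$ is an affine space Zariski-locally on $S$, and in particular it is affine. A finitely presented locally polynomial algebra is the symmetric algebra of a projective module \cite{BCW}, so (1) follows.

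For (2), let $F$ be the function field of $S$. Put $L=F$ if the fibers of $G$ are split, and $L=\overline F$ otherwise. By a \textit{model} we mean the reduced closure of the image of an $S$-morphism $\Spec L\to(\mathbf P^1_S)^N$. Models are integral, and they are proper, surjective and generically finite over $S$. They are birational over $S$ if $L=F$. Any finite set of models is dominated by a single one.

Let $\mathscr Z$ be the space of valuation rings of $L$ having a center on $S$. It is quasi-compact, and taking centers gives a continuous surjection from $\mathscr Z$ onto each model \cite[VI, \S17]{ZS}. For $R\in\mathscr Z$, the fibers of $G_R$ are split: when $L=\overline F$, this is because all residue fields of $R$ are algebraically closed. So $X_R\cong\bA^n_R$ by Theorem~\ref{thm:valuation}.

If $\Spec D\subset S$ is an affine open containing the center of $R$, then this isomorphism is defined over some $D[f_1,\dots,f_N]\subset R$. The spectrum of this ring is an open neighborhood of the center of $R$ on the model defined by the $f_i$. The preimages of finitely many such neighborhoods cover $\mathscr Z$, and we take $S'$ to dominate the corresponding models. If $S$ is a Dedekind scheme, then $S'\to S$ is flat. Being proper and generically finite, it is then finite.
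\end{proof}

\section{Linear algebraic groups over a DVR}

In this section we prove Theorem~\ref{thm:linear}. Until the final proof, $R$ is a complete DVR with algebraically closed residue field.

\begin{definition}
A smooth affine $R$-group scheme $\sE$ with connected fibers is \textit{charted} if there are an open subscheme $W\subset\sE$ and an open embedding $W\to(\Gm^r\times\bA^d)_R$ whose special fiber is a standard chart of $\sE_k$.
\end{definition}

If $\sE$ is charted, then \textit{every} standard chart of $\sE_k$ arises in this way. Indeed, inner automorphisms lift by Hensel's lemma, elements of $\mathrm{GL}_r(\mathbf Z)$ act over $R$, and tame automorphisms lift by Lemma~\ref{lem:tame}(1). A split reductive group scheme is charted by its big cell \cite[XXII, 4.1.2]{SGA3}, since the root coordinates on $U^-$ and $U$, ordered by absolute height, are triangular.

\subsection{Two constructions}

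\begin{lemma}\label{lem:dilatation}
Let $\sE$ be charted, and let $H\subset\sE_k$ be a smooth connected closed subgroup of codimension $c$. The dilatation $\sE'$ of $\sE$ along $H$ is charted, and the cokernel of $\Lie\sE'\to\Lie\sE$ has length $c$.
\end{lemma}

\begin{proof}
Lift the standard chart $(t,s,x,y)$ of Lemma~\ref{lem:subgroup} to an open subscheme $W\subset\sE$, and let $W'$ be the preimage of $W$ in $\sE'$. Put $w=(s-1,y)$ and $z=w/\pi$. The dilatation of $\Gm^r\times\bA^d$ along $\{\pi=w=0\}$ is the open subscheme of $\Spec R[t^{\pm1},x,z]$ on which the functions $s_i=1+\pi z_i$ are invertible. Hence $(t,x,z)$ is an open embedding of $W'$, and it identifies $W'_k$ with $\Omega_H\times\bA^c$.

The assertion about Lie algebras follows, since $W'$ contains the identity section. It also follows that $q\colon\sE'_k\to H$ is smooth and surjective, with kernel isomorphic to $\bA^c$ as a scheme. So the kernel is connected and unipotent, and $\sE'_k$ is connected.

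We check the hypothesis of Lemma~\ref{lem:extension}. Let $(g,h)\in\sE'(k)^2$ lie over $V$ or $1\times T_H$, and lift it to $\sE'(R)^2$. Two-sided translation by this lift defines compatible automorphisms $\varphi$ of the schemes $\sE'$ and $\sE$. On $\Omega$ we have $\varphi^*w=Lw$, with $L$ as in Lemma~\ref{lem:subgroup}(2). In a neighborhood in $\sE$ of any point of $\Omega_H$, we can therefore write
\[
\varphi^*w=\widetilde Lw+\pi\widetilde b,
\]
where $\widetilde L$ lifts $L$ and $\widetilde b$ is regular. Pull back to $\sE'$, divide by $\pi$, and restrict to the special fiber. This shows that $\varphi^*z-L|_{\Omega_H}z$ is pulled back from $\Omega_H$, which is \eqref{eq:affine}.

Thus $(t,x,z-f)$ is a standard chart of $\sE'_k$ for some $f\in k[t^{\pm1},x]^c$. Lifting $f$ to $R[t^{\pm1},x]^c$ shows that $\sE'$ is charted.
\end{proof}

\begin{lemma}\label{lem:vector}
Let $\sE$ be charted, and let
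\[
1\to M\to Q\to\sE_K\to1
\]
be an extension of $K$-groups, in which $M$ is a vector space with a linear action of $\sE_K$. Let $G$ be a smooth affine $R$-group scheme, and let $f\colon G_K\to Q$ be a homomorphism whose composite with $Q\to\sE_K$ extends to $G\to\sE$. Then $f$ extends to a homomorphism from $G$ to a charted model $\sE'$ of $Q$.
\end{lemma}

\begin{proof}
Since $\sE_K$ is affine, the $M$-torsor $Q\to\sE_K$ has a section, which we take to preserve the identity. So $Q=M\times\sE_K$ as a scheme, with multiplication
\[
(m,g)(m',g')=(m+gm'+\gamma(g,g'),\ gg')
\]
for a morphism $\gamma\colon\sE_K\times\sE_K\to M$. There is an $\sE$-stable lattice $\mathscr M\subset M$ \cite[\S2.2]{Serre}. After replacing it by $\pi^{-N}\mathscr M$ for large $N$, both $\gamma$ and the first component of $f$ extend to morphisms with target $\mathscr M$. The same formula then makes $\sE'=\mathscr M\times\sE$ a smooth affine group scheme, and $f$ extends to a homomorphism $G\to\sE'$.

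Lift to $W\subset\sE$ a standard chart $(t,x)$ with $x$ triangular for $V=U^-\times U$. Choose linear coordinates $z$ on $\mathscr M$ in which $U^-$ acts on $\mathscr M_k$ by lower unitriangular matrices. By the multiplication law, \eqref{eq:affine} holds with $L$ the matrix of $q(g)$ on $\mathscr M_k$. Lemma~\ref{lem:extension} shows that, after subtracting functions of $(t,x)$ from $z$, the open embedding $(t,x,z)$ of $\mathscr M\times W$ reduces to a standard chart.
\end{proof}

\subsection{Existence of charts}

We use the following two results.
\begin{itemize}
\item Over an algebraically closed field, the unipotent radical of a connected linear algebraic group has a filtration by normal subgroups of that group, whose successive quotients are vector groups with linear action \cite{McNinch}.
\item Let $G$ be a smooth affine group scheme over a DVR, and let $\sE$ be a reductive group scheme. After an extension of DVRs and a conjugation by an element of $\sE(K)$, any homomorphism $G_K\to\sE_K$ extends to a homomorphism $G\to\sE$ \cite[Lemma 3.14(1)]{Cotner}.
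\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By the first result, after extending $R$ there is a chain $1=N_0\subset\dots\subset N_l$ of normal subgroups of $G_K$ such that each $N_i/N_{i-1}$ is a vector group with linear action and $G_K/N_l$ is split reductive. By the second, after a further extension, the quotient map extends to a homomorphism from $G$ to a split reductive model of $G_K/N_l$. These properties persist under extension, so we can also assume that $R$ is complete and $k$ is algebraically closed.

Applying Lemma~\ref{lem:vector} successively to $G_K/N_{l-1},\dots,G_K/N_0$, we obtain a charted group $\sE$ and a homomorphism $G\to\sE$ which is an isomorphism on generic fibers. Among all such homomorphisms, choose one for which the cokernel of $\Lie G\to\Lie\sE$ has minimal length.

The image $H$ of $G_k$ is a smooth connected closed subgroup of $\sE_k$, and $G\to\sE$ factors through the dilatation along $H$. By Lemma~\ref{lem:dilatation} and minimality, $H=\sE_k$. Hence $G_k\to\sE_k$ is faithfully flat, and $G\cong\sE$ by Lemma~\ref{lem:birational}. This gives $W$.

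It remains to cover $G$ by translates. The set $G(R)$ surjects onto $G(k)$, so it is dense in $G_k$. It is also dense in $G_K$, because a nonzero function on $G_K$ can be scaled to a function on $G$ with nonzero reduction. For any geometric point $g$ of $G$, the image of $G(R)$ therefore meets the nonempty open subset $gW^{-1}$ of the geometric fiber. Thus $g$ lies in a $G(R)$-translate of $W$.
\end{proof}

\end{document}
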